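# Irreducibility of preperiodic critical loci in every degree at least three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the curve of cubic polynomials with a marked critical point of preperiod $k$ and period $n$ is irreducible for all $k$ and $n$. The same holds for the corresponding loci of polynomials, and of rational maps, in every degree $d\ge3$.

## 1. Introduction

A point $c$ has *type* $(k,n)$ under $f$ if $c,f(c),\dots,f^{k+n-1}(c)$ are distinct and $f^{k+n}(c)=f^k(c)$. Milnor [M2] asked whether the curve of cubic polynomials with a critical point of type $(0,n)$ is irreducible. Buff, Epstein and Koch [BEK] stated the conjecture for every type $(k,n)$. Patra [P1, Conjectures 1.1 and 6.5] stated it for polynomials of every degree $d\geq3$, with any lower bound $m<d$ on the local degree of the critical point.

To my knowledge, the cases proved so far are:

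- $d=3$, $k=0$ (Arfeux and Kiwi [AK]);
- $d=3$, $n=1$ (Buff, Epstein and Koch [BEK], who also treat quadratic rational maps with $n=1$);
- $d=3$, $n=2$ (Patra [P2]);
- $d$ an odd prime, $n=1$, any $m<d$ (Patra [P1]).

We prove these conjectures in full and extend them to rational maps.

**Theorem 1.** *Let $d\ge3$, $2\le m\le d-1$, $k\ge0$ and $n\ge1$. Consider pairs $(f,c)$ over $\mathbb C$, where $f$ has degree $d$ and $c$ is a critical point of type $(k,n)$ and local degree at least $m$.*

1. *For polynomials $f$, the affine conjugacy classes of such pairs form an irreducible variety of dimension $d-m$.*
2. *For rational maps $f$, the Möbius conjugacy classes form an irreducible variety of dimension $2d-1-m$.*

*The same holds with local degree exactly $m$.*

The theorem of [AK] is the case $d=3$, $k=0$ of part 1, and we do not use it. The conjecture for quadratic rational maps is not addressed here.

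Most of the work concerns one family. Put $e=d-1$ and
$$f(z)=z^{e}(z-a)+v,\qquad x_j=f^j(0).$$
Let $X_{k,n}$ be the set of $(a,v)\in\mathbb C^2$ for which $0$ has type $(k,n)$. Conjugation by $z\mapsto\zeta z$, with $\zeta^e=1$, acts by $(a,v)\mapsto(\zeta a,\zeta v)$. We call these maps *rotations*.

**Theorem 2.** *The curve $X_{k,n}$ is nonempty, and the rotations permute its irreducible components transitively. The derivative $\partial_v(x_{k+n}-x_k)$ vanishes identically on none of them.*

**Method and credit.** Escape regions and kneading sequences come from [M2], and their description by Puiseux series from [BKM]. From [AK] we take the plan of improving a kneading sequence by two moves, measuring progress by its first run of ones. Our moves are different. Instead of crossing hyperbolic components, we follow the boundary of a wake of a fixed point and use the argument principle. Our wakes resemble the faces in [BM], the first move resembles the monodromy in [BDK], and Lemma 7 adapts arguments on limits of rays from [PR, AK].

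We use the following standard facts about polynomials. For (F1)–(F3) see [DH, Exposés VIII–X], [GM, Appendices A, B] and [M1]. For (F4) see [BH].

**(F1)** A smooth (non-bifurcating) external ray of period $\mu$ lands at a repelling or parabolic periodic point. In the repelling case, the closed ray persists and moves continuously under perturbation, landing at the continuation of that point. In the parabolic case, $(f^\mu)'=1$ at the point, and the components of its immediate basin have period $\mu$.

**(F2)** Each cycle of parabolic Fatou components contains a critical point with infinite orbit. If every critical point is preperiodic or lies in a parabolic basin, then the Julia set is connected and locally connected. The bounded Fatou components are then Jordan domains in attracting or parabolic basins.

**(F3)** If cycles of exact period $n$ converge to a cycle of period $n'<n$, its multiplier is a primitive $(n/n')$-th root of unity.

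**(F4)** (Wringing.) A monic polynomial $f=f_1$ lies in a holomorphic family of monic polynomials $f_\tau$, $\operatorname{Re}\tau>0$. Each is topologically conjugate to $f$ by a map that reads $\zeta\mapsto\zeta|\zeta|^{\tau-1}$ in Böttcher coordinates.

## 2. Escape regions

The curve $X_{0,1}$ is the line $v=0$, so assume $(k,n)\ne(0,1)$ in §§2–5.

The set $X_{k,n}$ is Zariski open in the curve $x_{k+n}-x_k=0$, whose equation is monic in $v$. Let $C$ be the normalization of an irreducible component of $\overline{X_{k,n}}$. It is a compact Riemann surface with finitely many punctures, and $a:C\to\mathbb C$ is proper. We regard points of $C$ as polynomials $f$.

The free critical point and its value are
$$\omega=ea/d,\qquad u=f(\omega)=v-e^ea^d/d^d .$$
Write $K$, $J$, $G$ and $\phi$ for the filled Julia set, Julia set, Green function and Böttcher coordinate. Write $R_f(t)$ for the external ray of angle $t$. Angles and directions at infinity are measured in turns. Put
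$$\mathcal E=\{f\in C:G(\omega)>0\},\qquad \Phi(f)=\phi(u)=\exp\big(G(u)+2\pi i\theta\big).$$
The components of $\mathcal E$ are the *escape regions*. Maps in $\mathcal E$ have no parabolic cycle, by (F2).

For $f\in\mathcal E$, let $\gamma_f$ be the part of the ray of angle $\theta$ from $u$ to $\infty$. Its two lifts starting at $\omega$ form a line, the *cut*. One side $E_1$ of the cut contains $a$ and maps conformally onto $\mathbb C\setminus\gamma_f$. The other side $E_0$ contains $0$. The directions of $E_1$ at infinity form an arc
$$(\vartheta,\vartheta+1/d),\qquad d\vartheta=\theta .$$
A ray is smooth unless some iterate of its angle is an endpoint of this arc.

The inverse of $f|_{E_1}$ maps the disk $\{G<G(u)\}$ relatively compactly into itself. Hence exactly one point of $K$ has its whole orbit in $E_1$. It is a repelling fixed point $y$.

The *kneading sequence* $\iota_1\iota_2\cdots$ is defined by $x_j\in E_{\iota_j}$, and we set $\iota_0=0$. It is constant on each escape region and invariant under rotations.

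**Lemma 3.** *There are finitely many escape regions, one for each puncture of $C$. On each, $\Phi$ is a finite unramified covering of $\mathbb C\setminus\overline{\mathbb D}$, and $x_j/a\to\iota_j$ at the puncture.*

*Proof.* If $|z|\ge\max(2|a|,|v|,3)$, then $|f(z)|\ge2|z|$. Since $v\in K$,
$$K\subset\{|z|<\max(2|a|,3)\}.\tag{1}$$
Near a puncture, $|u|\asymp|a|^d$, and $G(z)=\log|z|+O(1)$ for $|z|\ge2|a|$. Thus $G(u)\to\infty$, and $\Phi$ is proper. Also $\gamma_f$ misses the disk $|z|\le2|a|$. The preimage of this disk has two components, containing $0$ and $a$, each of diameter $o(|a|)$. They miss the cut, so $x_j/a\to\iota_j$.

Apply (F4) to a generic point of an escape region $\mathcal U$. This gives a holomorphic map $\sigma$ from the right half-plane to $\mathcal U$ with $\Phi\circ\sigma=\exp$. The fibres of $\Phi$ are finite, so $\sigma$ has a period $2\pi ir$ with $r\geq1$ an integer. The induced map on the quotient is proper, hence onto $\mathcal U$. So $\Phi|_{\mathcal U}$ is unramified and $\mathcal U$ is a punctured disk. ∎

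The type of $0$ can degenerate at finitely many points of $C$. The next lemma controls this.

**Lemma 4.** *Let $f_0\in C$.*

(a) *If $k=0$, then $0$ has exact period $n$ under $f_0$.*

(b) *If $x_j(f_0)$ is periodic for some $j<k$, then $x_{k-1}(f_0)$ is a critical point of exact period $n$.*

(c) *If $k\ge2$ and $v(f_0)$ is periodic, then its cycle contains $\omega$. If also $a(f_0)=0$, then $n\mid k-1$ and $x_n/a\to e/d$ as $f\to f_0$.*

*Proof.* Part (a) follows from (F3). In (b), the points $x_{k-1}$ and $x_{k-1+n}$ coincide at $f_0$, while nearby they are distinct and have the same image. So $x_{k-1}(f_0)$ is critical, and (F3) gives its period.

For (c), by (b) we need only treat the case $x_{k-1}(f_0)=0$. Then $n\mid k-1$ and $x_n(f_0)=0$. Since $f^n(z)=x_n+O(z^2)$, induction gives
$$x_{jn}=x_nw_j\quad(j\ge1),\qquad w_j\text{ holomorphic near }f_0,\quad w_j(f_0)=1.\tag{2}$$
The divided difference of $f$ at $x_{k-1}$ and $x_{k-1+n}$ vanishes. Dividing it by $x_n^{e-1}$ gives $(d+o(1))x_n=(e+o(1))a$. Hence $x_n/a\to e/d$, and $a=\omega=0$ at $f_0$. ∎

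Put $N=k+n-1$. Put $h=k$ if $n\ge2$, and $h=k-1$ if $n=1$. Call a kneading sequence *distinguished* if it begins with $0^h1^{N-h}$.

**Lemma 5.** *Up to rotation, exactly one component of $X_{k,n}$ has an escape region with distinguished sequence. On it, $\partial_v(x_{k+n}-x_k)\not\equiv0$.*

*Proof.* Put $s=a^{-e}$ and $\xi_j=x_j/a$. The equation $x_{k+n}=x_k$ is equivalent, multiplicities included, to the system
$$\xi_j^e(\xi_j-1)=s(\xi_{j+1}-\xi_1)\quad(1\le j\le N),\qquad \xi_{N+1}=\xi_k,\quad\xi_0=0 .$$
At $s=0$, the point $(0,\dots,0,1,\dots,1)$ with $h$ zeros is a solution of multiplicity $e^h$. So for small $s$ there are $e^h$ nearby solutions, counted with multiplicity. They have type $(k,n)$, because their sequence $\iota_0\iota_1\cdots$ has preperiod $k$ and period $n$.

Write such a solution as a Puiseux series in $s$. Then $\operatorname{ord}\xi_{h+1}=0$ and
$$\operatorname{ord}(\xi_{j+1}-\xi_1)=e\operatorname{ord}\xi_j-1\qquad(1\le j\le h).$$
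If $\operatorname{ord}\xi_1\ge1/(e-1)$, induction gives the same bound for $\xi_{h+1}$, which is false. So $\operatorname{ord}\xi_1<1/(e-1)$. Induction now gives $\operatorname{ord}\xi_{j+1}=e\operatorname{ord}\xi_j-1<\operatorname{ord}\xi_j$ for $j\le h$. Therefore
$$\operatorname{ord}\xi_1=(1+e+\dots+e^{h-1})/e^h .$$
This fraction is reduced, so the solution has at least $e^h$ conjugates under monodromy in $s$. These are all the nearby solutions, and each is simple. Finally, $(s,\xi_1)$ determines $(a,v)$ up to rotation. ∎

## 3. Wakes

Fix $\mu\ge2$ and put
$$\alpha=\frac1{d^\mu-1},\qquad\beta=d\alpha,\qquad\mathcal O=\{\alpha,d\alpha,\dots,d^{\mu-1}\alpha\},$$
$$\alpha_l=\frac{\alpha+l}d,\qquad\beta_l=\frac{\beta+l}d\qquad(l\in\mathbb Z).$$
Then $\alpha_l<\beta_l<\alpha_{l+1}$. The least element of $\mathcal O$ is $\beta_0$ and the greatest is $\alpha_1$.

A *strip* is a component of $\{f\in\mathcal E:\alpha<\theta<\beta\}$. It has *index* $l\in\mathbb Z/d$ if $\vartheta\in(\alpha_l,\beta_l)$ on it. It is bounded in $\mathcal E$ by two parameter rays: its *lower wall*, where $\vartheta=\alpha_l$, and its *upper wall*, where $\vartheta=\beta_l$. By Lemma 3, every escape region contains strips of every index.

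Let $\Omega\subset C$ be the set where the rays with angles in $\mathcal O$ are smooth, land at repelling points, and have closures missing $u$. It is open by (F1). Its complement consists of the finitely many parameter rays with $\theta\in\mathcal O$, together with a set $Z\subset C\setminus\mathcal E$. At a point of $Z$, the rays $\mathcal O$ land either on a parabolic cycle or on a repelling cycle containing $u$.

Thus on $Z$, either $f^\mu$ has a multiple fixed point or $f^\mu(u)=u$. These algebraic conditions fail on $\mathcal E$, so $Z$ is finite. Each parameter ray with $\theta\in\mathcal O$ has a connected accumulation set contained in $Z$, so it lands.

A *wake* is a component $W$ of $\Omega$ containing a strip of index $0$. In that strip the rays $\mathcal O$ lie in $E_1$, so they all land at $y$. By (F1) they land at a common repelling fixed point $y(f)$ throughout $W$.

These rays bound sectors $A_1,\dots,A_\mu$. For $j<\mu$, the sector $A_j$ has directions $(d^{j-1}\alpha,d^j\alpha)$. This arc is shorter than $1/d$, so $f$ maps $A_j$ conformally onto $A_{j+1}$ (see [GM]). Put $A=A_1$.

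**Lemma 6.** *Let $W$ be a wake.*

(a) *No point of $A$ returns to $A$ in fewer than $\mu$ steps.*

(b) *In a strip of index $0$, we have $\overline A\subset E_1$, and $A$ contains every point of $K$ whose itinerary begins with $1^{\mu-1}0$.*

(c) *We have $u\in A$ throughout $W$, and $W\cap\mathcal E$ is a union of strips.*

(d) *Each $x_j$ either equals $y$ throughout $W$ or stays in one sector.*

*Proof.* Part (a) is clear. In (b), the sectors $A_1,\dots,A_{\mu-1}$ have closures in $E_1$, so $E_0\subset A_\mu$. Now pull back by the injective map $f|_{E_1}$. Part (c) holds because $u$ never meets the closed rays. For (d), note that $y$ is a simple zero of $f^{k+n}-f^k$, and $x_j$ is always a zero. So the condition $x_j=y$ is open and closed in $W$. ∎

Let $Q$ be the component of $f^{-1}(A)$ containing $\omega$. In a strip of $W$ it contains the cut. In our applications $v\neq y$. Then $f^{-1}(\partial A)$ contains no critical point and moves continuously over $W$. The position of each $x_j$ relative to it is constant.

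A *vertex* of $W$ is the landing point of a wall of one of its strips. By (c), each such wall has $W$ on exactly one side. With walls oriented outward, this side is opposite for lower and upper walls. The finitely many parameter rays of $C\setminus\Omega$ landing at a vertex divide a small disk into sectors. Each sector lying in $W$ is therefore bounded by one upper and one lower wall. In particular, **both an upper and a lower wall of $W$ land at every vertex**.

For each vertex $f_0$, choose a *test sequence* $f_\nu\in W$, $f_\nu\to f_0$, such that each $f_\nu$ either lies outside $\mathcal E$ or has $\theta=\theta_*:=(\alpha+\beta)/2$. This is possible because every arc in $W$ from an upper wall to a lower wall contains such a parameter.

**Lemma 7.** *Let $f_0$ be a vertex. The rays $R_{f_0}(t)$, $t\in\mathcal O$, land at the fixed point $y_0=\lim y(f_\nu)$. Let $\Lambda$ be the union of these closed rays and, if $y_0$ is parabolic, its immediate basin.*

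(a) *The set $\Lambda$ contains $u(f_0)$. It contains all finite limit points of the rays $R_{f_\nu}(t)$, $t\in\mathcal O$, and of $\gamma_f$ as $f\to f_0$ along a wall.*

(b) *If $x_j(f_0)=y_0$, then $j\ge k\ge1$. Moreover, either $n=1$, or $n=\mu$ and $y_0$ is parabolic.*

*Proof.* Since $f_0\in Z$, (F2) applies to $f_0$. Put $F=f_0^\mu$, and let $B$ be the union of the periodic parabolic Fatou components.

If $B\neq\emptyset$, it is a single cycle of $\mu$ components, containing $\omega$ but not $0$. So $F$ has degree two on each component. A parabolic Blaschke product of degree two has only one fixed point on the circle. Hence each component has exactly one $F$-fixed boundary point.

Let $f_\nu\to f_0$ be the test sequence or a sequence on a wall. Consider the corresponding closed rays, or arcs $\gamma_{f_\nu}$, of angle $t\in\mathcal O$. Let $L$ be a subsequential Hausdorff limit in the sphere. It is a continuum containing $R_{f_0}(t)$. We claim that
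$$L\subset R_{f_0}(t)\cup\{\infty\}\cup B\cup\operatorname{Fix}F.\tag{3}$$

Let $p\in L\cap\mathbb C$ be the limit of points of potential $g_\nu>0$ on these arcs. If $G(p)>0$, then $p\in R_{f_0}(t)$. Otherwise $g_\nu\to0$, and we consider
$$\psi_\nu(w)=\phi_{f_\nu}^{-1}\big(\exp(g_\nu w+2\pi it)\big),\qquad\operatorname{Re}w>1/d,\quad|\arg w|<\pi/4,$$
where $\phi^{-1}$ is continued down the rays. These maps are defined for large $\nu$:

- Outside $\mathcal E$ this is clear.
- On a wall it follows from $g_\nu\ge G(u)=dG(\omega)$.
- If $\theta=\theta_*$, continuation to $\exp(g+2\pi i(t+\delta))$ fails only if $d^j(t+\delta)\equiv\theta_*$ and $d^jg\le G(u)$ for some $j$. This forces $|\delta|/g\ge\operatorname{dist}(\theta_*,\mathcal O)/G(u)$, which tends to infinity.

The $\psi_\nu$ are locally bounded. A limit $\psi$ takes values in $K(f_0)$ and satisfies $\psi(1)=p$ and $\psi(d^\mu)=F(p)$. If $\psi$ is constant, then $F(p)=p$. Otherwise $p$ lies in an $F$-invariant bounded Fatou component. This component is not attracting, since $p$ is a limit of escaping points of nearby maps. So $p\in B$, proving (3).

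Each connected component of the right side of (3) contains exactly one finite fixed point of $F$. Hence $L$ meets $J(f_0)$ only in the landing point of $R_{f_0}(t)$. A limit of $y(f_\nu)$ is a fixed point in $L$, so it is this landing point, for every $t\in\mathcal O$. This proves the first assertion and (a).

For (b), the fixed point $y_0$ lies in the Julia set and is not critical. So $k\ge1$, and Lemma 4(b) gives $j\ge k$. The rest follows from (F3) and (F1). ∎

**Legs.** Let $f_0$ be a vertex with $x_j(f_0)\ne y_0$. By (F2) there is a simple arc from $x_j(f_0)$ to $\infty$ that misses $\Lambda$ and all other points of the orbit of $0$. Indeed, if $x_j(f_0)\in J$, take an external ray. Otherwise $x_j(f_0)$ lies in an attracting basin. Then take an arc in its Fatou component to a suitable boundary point, followed by an external ray.

For $f$ near $f_0$, translate this arc so that it starts at $x_j(f)$. We call it a *leg* of $x_j$. Its direction at infinity is constant and is not in $\mathcal O$. By Lemma 7(a):

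> **(L)** A leg misses $u$ for $f$ near $f_0$. It misses $\gamma_f$ for $f$ near $f_0$ on a wall. It misses $\partial A$ for $f=f_\nu$ with $\nu$ large.

## 4. Two moves

By a *sequence of $C$* we mean the kneading sequence of one of its escape regions. Rotating $C$ does not change its set of sequences.

**Proposition 8.** *Suppose $C$ has a sequence beginning with $0^i1^{\mu-1}0$, where $i\ge1$ and $\mu\ge2$. Suppose that $\mu\ne n$ or $i<k$. Then $C$ has a sequence beginning with $0^{i-1}1^\mu$.*

*Proof.* Let $\mathcal U$ be an escape region with the given sequence. On it, $v,x_i\in E_0$ and $x_{i+1}\in E_1$.

**Step 1. After a rotation, $\mathcal U$ has a strip of index $0$ in which $x_i\in Q$.**

By Lemma 3 there is a path in $\mathcal U$ parametrized by a real lift of $\vartheta$. Along it choose, continuously:

- an $e$-th root $\Psi$ of $f(z)-v=z^e(z-a)$ on $\overline{E_0}$, whose argument tends to $2\pi d\vartheta/e$ along the arm of the cut with direction $\vartheta$;
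- an $e$-th root $\chi$ of $z-v$ on $E_1$, whose argument tends to $2\pi t/e$ in the direction $t\in(\vartheta,\vartheta+1/d)$.

The ratio $\Psi(x_i)/\chi(x_{i+1})$ is an $e$-th root of unity, so it is constant along the path.

Fix $\vartheta_0\in(\alpha_0,\beta_0)$, and take $\vartheta=\vartheta_0+r/e$ with $r\in\mathbb Z$. Then $\gamma_f$ has direction $d\vartheta-r\in(\vartheta,\vartheta+1/d)$, so it lies in $E_1$. The root of unity $\Psi/(\chi\circ f)$ is constant on the cut. Evaluating it at infinity shows that $\Psi(\omega)/\chi(u)$ has argument $2\pi r/e$.

Choose $r$ so that $\Psi/(\chi\circ f)$ takes the same value at $\omega$ and at $x_i$. Rotate by $-r/e$ turns, so that $f$ lies in a strip of index $0$.

By Lemma 6(b), $x_{i+1}\in A$ and $v\notin\overline A$. So $f:Q\to A$ has degree two, and each point of $A\setminus\gamma_f$ has one preimage in $Q$ on each side of the cut. The function $\Psi/(\chi\circ f)$ is constant on the connected set $Q\cap\overline{E_0}$. Hence $\Psi$ takes the same value at $x_i$ as at the preimage of $x_{i+1}$ in $Q\cap E_0$. The values of $\Psi$ distinguish the $e$ preimages in $E_0$, so $x_i\in Q$.

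**Step 2. The other symbols.**

Let $W$ be the wake containing this strip. Throughout $W$, the directions of $Q$ are $(\alpha_0,\beta_0)\cup(\alpha_1,\beta_1)$. Since $Q$ contains the cut and $d\ge3$, every strip of $W$ has index $0$. So one component of $\mathbb C\setminus Q$ lies in $E_1$ in every strip, and the other lies in $E_0$.

If $1\le j<i+\mu$ and $j\ne i$, then $x_{j+1}\notin A$, by Lemma 6(a),(b). Thus $x_j\notin Q$, and $\iota_j$ is the same in all strips of $W$. It remains to find a strip with $\iota_i=1$. Fix a vertex $f_0$.

**Step 3. We have $x_{i+1}(f_0)\ne y_0$.**

Suppose otherwise. By Lemma 7(b), $i+1\ge k$ and $n\in\{1,\mu\}$. Since $x_{i+1}\in A$ is periodic, $n=\mu$. The hypothesis then gives $i=k-1$.

The points $x_i$ and $x_{i+\mu}$ are generically distinct preimages of $x_{i+1}$, and both lie in $E_0$ in the strip of Step 1. So $x_{i+\mu}\notin Q$ throughout $W$.

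Along the test sequence, $x_{i+1}$ and $x_{i+\mu}$ tend to $y_0$. Follow the segment from $x_{i+1}$ to $y$ until it first meets $\partial A$, at $p_\nu$. The point $p_\nu$ has a preimage
$$q_\nu\in\overline{R_{f_\nu}(\beta_0)}\cup\overline{R_{f_\nu}(\alpha_1)}\subset\partial Q .$$
By Lemma 7(a), every limit of $q_\nu$ lies in $\Lambda\cap f_0^{-1}(y_0)=\{y_0\}$.

The maps $f_\nu$ are injective on a fixed neighbourhood of $y_0$. So the segment lifts to a path in $f_\nu^{-1}(A)$ from $x_{i+\mu}$ to $q_\nu$. The only component of $f_\nu^{-1}(A)$ adjacent to the noncritical point $q_\nu$ is $Q$. Hence $x_{i+\mu}\in Q$, a contradiction.

**Step 4. Crossing the vertex.**

Take a leg of $x_{i+1}$. By (L), it lies in $A$ for $f=f_\nu$. We have $x_{i+1}(f_0)\ne v(f_0)$, because a fixed disk about $x_{i+1}(f_0)$ lies in $A$ for large $\nu$, whereas $v\notin A$.

So the leg misses both critical values. It lifts, continuously in $f$, to a path from $x_i$ to $\infty$ with a constant direction $t$. For $f=f_\nu$ this path lies in $Q$, so
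$$t\in(\alpha_0,\beta_0)\cup(\alpha_1,\beta_1).$$

On the walls near $f_0$, the path misses the cut, by (L). The directions of $E_1$ are $(\alpha_0,\alpha_1)$ on a lower wall and $(\beta_0,\beta_1)$ on an upper wall. One of these arcs contains $t$, and both kinds of wall land at $f_0$. So $\iota_i=1$ on some wall, and hence in its strip. ∎

**Proposition 9.** *Suppose $C$ has a sequence beginning with $1^{\mu-1}0$, where $\mu\ge2$ and $(k,n)\ne(0,\mu)$. Then $C$ has a sequence beginning with $1^\mu$, or a nonzero sequence beginning with $0^{\mu-1}$.*

*Proof.* If $k\le1$, then $\mu<n$. Indeed, the sequence is then $n$-periodic, with $\iota_n=0$ if $k=0$. If $k=1$, then $x_n=a$ and $\iota_n=1$.

Let $W$ be a wake containing a strip of index $0$ of the given escape region. By Lemma 6, $u,v\in A$ throughout $W$. So $Q=f^{-1}(A)$ has degree $d$ over $A$. Its complement has $d$ components $T_l$, with directions $[\beta_l,\alpha_{l+1}]$. In a strip of index $l$, the component $T_l$ lies in $E_1$ and the others lie in $E_0$.

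We have $x_1,\dots,x_{\mu-1}\in T_0$. So the sequence of a strip of $W$ begins with $1^{\mu-1}$ if its index is $0$, and with $0^{\mu-1}$ otherwise.

**Step 1. The index increases at each vertex.**

At a vertex $f_0$ we have $v\ne y_0$. Otherwise Lemma 7(b) would give $k=1$ and $n\le\mu$. So $v\notin\Lambda$, whence $v\neq u$ and $a\ne0$.

Let $\sigma_v$ be a leg of $v$, and let $\sigma_a$ be its lift starting at $a$. By (L), the direction of $\sigma_v$ lies in $(\alpha,\beta)$. So the direction $t$ of $\sigma_a$ lies in some $(\alpha_l,\beta_l)$.

On the walls near $f_0$, the arc $\sigma_a$ misses the cut, so it lies in $E_1$. Therefore the upper walls at $f_0$ have $\vartheta=\beta_{l-1}$, and the lower walls have $\vartheta=\alpha_l$. It follows that $W$ has strips of every index.

Suppose the proposition fails, and put $x=x_\mu$. Then:

> $(*)$ We have $x\in E_0$ in every strip of $W$, and every strip of nonzero index has the zero sequence.

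In particular $k\ne1$. Also $x_{\mu+1}\ne v$ at every point of $Z$. For $k=0$ this follows from Lemma 4(a). For $k\ge2$ it follows from Lemma 4(c), since $\omega$ is not periodic at points of $Z$.

Remove the part $|\Phi|\ge2$ from $W$. Apart from isolated points of $Z$, the boundary of what remains is a finite union of oriented loops. Each loop runs out along a lower wall, across a strip, in along an upper wall to a vertex, out along the adjacent lower wall, and so on. We apply the argument principle to these loops twice.

**Step 2. The function $x-a$ has a zero in $W$.**

Along a loop, lift $\vartheta$ to $\mathbb R$, letting it jump from $\beta_{l-1}$ to $\alpha_l$ at each vertex. Its total increase is a positive integer.

On strips and walls, take the branch of $\arg(z-a)$ on $E_0$ with limiting values in $2\pi(\vartheta+1/d,\vartheta+1)$, and evaluate it at $x$. This argument of $x-a$ extends continuously through each vertex. Indeed, on both walls there, it comes from the branch on $\mathbb C\setminus\sigma_a$ with limiting values in $2\pi(t,t+1)$. Moreover $x\notin\sigma_a$ at the vertex, because $x_{\mu+1}\notin\sigma_v$.

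So the winding number of $x-a$ along each loop is the total increase of $\vartheta$, which is positive. The equality $x=a$ implies $x_{\mu+1}=v$, so it does not occur on $Z$. Hence $x-a$ has a zero in $W$.

At any such zero, $v$ has period dividing $\mu$. For $k=0$ this contradicts Lemma 4(a). So $k\ge2$. By Lemma 4, the cycle of $v$ has length $n$ and contains $u$. Since $u,v\in A$, Lemma 6(a) gives $n=\mu$ and $u=v$, that is, $a=0$. Lemma 4(c) then gives $\mu\mid k-1$ and $x/a\to e/d=\omega/a$. Consequently
$$\eta=\frac{x-\omega}{x-a}$$
has a zero in $W\setminus\mathcal E$ and no pole in $W\cup Z$.

**Step 3. The function $\eta$ has winding number zero along each loop.**

This will be the desired contradiction. On strips and walls, put
$$\log\eta=\lambda(\omega)-\lambda(a),$$
where $\lambda$ is any branch of $\log(z-x)$ on $\overline{E_1}$. This is well defined and continuous.

To extend it through a vertex $f_0$, it suffices to find a simple arc $\sigma$ from $x$ to $\infty$, moving continuously with $f$ near $f_0$, with two properties. It must miss $a$ and $\omega$, and on the walls it must miss the cut. We can then take $\lambda$ on $\mathbb C\setminus\sigma$.

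If $x_{\mu+1}(f_0)\ne y_0$, lift a leg of $x_{\mu+1}$ and use (L).

Suppose $x_{\mu+1}(f_0)=y_0$. By Lemma 7(b), $y_0$ is parabolic and $k\le\mu+1$. Since $\mu\mid k-1$, we get $k=\mu+1$. Thus $x$ and $x'=x_{2\mu}$ are generically distinct, they have the same image, and $x'(f_0)=y_0$.

Let $V$ be the component of $f^{-1}(\mathbb C\setminus\sigma_v)$ containing $\omega$. It has degree two, and the other components have degree one. At $f_0$, the set $\Lambda$ is connected and forward invariant, contains $\omega$, and misses $\sigma_v$. So $x'(f_0)\in\Lambda\subset V$.

On the walls near $f_0$, the cut lies in $V$, so $f$ is injective on $V\cap E_0$. By Step 1, one of these walls bounds a strip of nonzero index. There $x,x'\in E_0$, by $(*)$. Hence $x(f_0)\notin V$.

Translate $\overline{R_{f_0}(\alpha)}$ so that it starts at $x_{\mu+1}(f)$. It misses $\sigma_v$, so it lifts to the degree-one component containing $x$. This lift misses $V\cup\{a\}$, and it is the required arc $\sigma$. ∎

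## 5. Proof of Theorem 2

By Lemma 5, it suffices to show that every $C$ has a distinguished sequence.

Some sequence of $C$ is nonzero. Otherwise, by Lemma 3, the function $v^e=(x_2-v)/(v-a)$ tends to $0$ at every puncture. Then $v\equiv0$ and $(k,n)=(0,1)$, which we excluded.

For a nonzero sequence, let $i$ be the number of initial zeros. Let $b\le\infty$ be the position at which its first run of ones ends. Among the finitely many nonzero sequences of $C$, choose one with $b$ maximal and, subject to that, $i$ minimal.

If $b=\infty$, then $x_{i+1}=y$ and $x_i\ne y$. So $n=1$ and $i=k-1$, and the sequence is distinguished.

Otherwise the sequence begins with $0^i1^{\mu-1}0$, where $\mu=b-i+1\ge2$.

- If $i=0$, either conclusion of Proposition 9 would increase $b$. So $(k,n)=(0,\mu)$, and the sequence is distinguished.
- If $i\ge1$, the conclusion of Proposition 8 would decrease $i$ without decreasing $b$. So $\mu=n$ and $i\ge k$. If $i>k$, periodicity would give $0=\iota_{i-1}=\iota_{i-1+n}=1$. So $i=k$, and the sequence is distinguished. ∎

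## 6. Proof of Theorem 1

We treat rational maps. For polynomials, set $q=1$ throughout.

**Normal form.** Consider
$$f=v+g,\qquad g(z)=\frac{z^m(z-a)p(z)}{q(z)},$$
where $p$ is monic of degree $d-1-m$, $q(0)=1$ and $\deg q\le d-1$. The parameters $(v,a,p,q)$ form an affine space, on which rotations act by conjugation. The family of Theorem 2 is the invariant plane
$$\Pi=\{p=z^{d-1-m},\ q=1\}.$$

Let $Y$ be the set of parameters for which $\deg f=d$, the point $0$ has type $(k,n)$, and its orbit avoids $\infty$. If $k=1$, require also that $x_n=a$. Then $Y\cap\Pi=X_{k,n}$.

A pair $(f,c)$ as in Theorem 1 is represented in $Y$ whenever $f$ has a fixed point off the orbit of $c$. Send that point to $\infty$, send $c$ to $0$, and rescale.

Such pairs are dense in our locus. In $\mathrm{Rat}_d\times\mathbb P^1$ the locus is locally defined by $m$ equations, so its components have dimension at least $2d+2-m\ge d+3$. Maps with only one fixed point are conjugate to $z+1/r(z)$ with $\deg r=d-1$, and they form a family of dimension $d+1$.

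The map from $Y$ to moduli space has finite fibres. So it suffices to show that $Y$ has pure codimension one and that rotations permute its components transitively.

**The equation of $Y$.** Write $x_j=N_j/M_j$, with $N_0=0$, $M_0=1$ and
$$M_{j+1}=M_j\,\hat q(N_j,M_j),\qquad N_{j+1}=vM_{j+1}+N_j^m(N_j-aM_j)\,\hat p(N_j,M_j).$$
Here $\hat p$ and $\hat q$ are the homogenizations of degrees $d-1-m$ and $d-1$. By induction, $\deg_vN_j\le d^{j-1}$ and $\deg_vM_j\le d^{j-1}-1$ for $j\ge1$. Put
$$H=N_{k+n}-N_k\,\frac{M_{k+n}}{M_k}\quad(k\ne1),\qquad H=N_n-aM_n\quad(k=1).$$
Then $H$ is a polynomial, and $Y$ is Zariski open in $\{H=0\}$.

The degree of $H$ in $v$ is at most $d^{k+n-1}$ if $k\ne1$, and at most $d^{n-1}$ if $k=1$. On $\{q=1\}$, $H$ is monic of exactly that degree. Hence the leading coefficient in $v$ of each factor of $H$ is a nonzero constant on $\{q=1\}$.

Let $Y_1$ be a component of $Y$. Its closure is $\{S=0\}$ for an irreducible factor $S$ of $H$. We have $\deg_vS>0$. Otherwise, for some fixed $g$, we would have $x_{k+n}=x_k$ for all small $v$. This is impossible, because $x_{j+1}-x_j$ vanishes at $v=0$ to order exactly $1+j(m'-1)$, where $m'=\operatorname{ord}_0g$.

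**Claim.** *The set $\{S=0\}$ contains a component of $X_{k,n}$.*

The set $\{S=0\}\cap\Pi$ is a curve, finite over the $a$-line, and $X_{k,n}$ is open in $\{H=0\}\cap\Pi$. So it suffices to find one point of $X_{k,n}$ at which $S=0$.

If $k\le1$, take any point of this curve with $|a|$ large. There $\omega$ escapes, so there is no parabolic cycle. By (F3), the cycle reached by $0$ has exact period $n$. If $k=1$, we also have $x_n=a\ne0$. So the type is $(k,n)$.

Let $k\ge2$. Restrict to the family $g=z^d-a^{d-m}z^m$, and let $C'$ be the normalization of a component of $\{S=0\}$ in this family. It is finite over the $a$-line. Its points over $a=0$ are postcritically finite maps $z^d+v\in\Pi$. By (F2) and (F3), the cycle reached by $0$ has exact period $n$ there.

Suppose none of these points has type $(k,n)$. At each of them, $x_{k-1}=x_{k-1+n}$ is a critical point, as in Lemma 4(b). So it equals $0$, and $n\mid k-1$. Formula (2) holds near such a point in the whole parameter space. Therefore the divided difference of $g$ at $x_{k-1}$ and $x_{k-1+n}$, divided by $x_n^{m-1}$, is holomorphic there. It vanishes on $Y_1$, hence on $C'$. This gives
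$$(d+o(1))\,x_n^{d-m}=(m+o(1))\,a^{d-m}.$$
Thus $\xi=x_n/a$ is holomorphic on $C'$, with $\xi^{d-m}=m/d$ over $a=0$.

Estimate (1) holds for this family too. So $\xi$ is bounded, hence constant. At the punctures,
$$\xi^d-\xi^m=(x_{n+1}-v)/a^d\to0 .$$
This contradicts $\xi^{d-m}=m/d$, and proves the Claim.

**Conclusion.** By Theorem 2, $\partial_vH\ne0$ at a generic point of each component of $X_{k,n}$. For $k=1$, this uses that $H|_\Pi$ divides $x_{n+1}-x_1$. So each component of $X_{k,n}$ lies in only one component of $\{H=0\}$.

By the Claim and Theorem 2, rotations permute the components of $Y$ transitively. This proves irreducibility. Counting parameters gives the dimension $2d-1-m$, or $d-m$ when $q=1$.

Finally, $Y_1$ dominates the space of $(a,p,q)$, since $\deg_vS>0$. So local degree exactly $m$ defines a nonempty Zariski open subset of our locus, which is irreducible of the same dimension. ∎

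## References

[AK] M. Arfeux, J. Kiwi, *Irreducibility of periodic curves in cubic polynomial moduli space*, arXiv:2012.14945.

[BDK] P. Blanchard, R. Devaney, L. Keen, *The dynamics of complex polynomials and automorphisms of the shift*, Invent. Math. 104 (1991).

[BEK] X. Buff, A. Epstein, S. Koch, *Rational maps with a preperiodic critical point*, arXiv:1806.11221.

[BH] B. Branner, J. Hubbard, *The iteration of cubic polynomials, Part I*, Acta Math. 160 (1988).

[BKM] A. Bonifant, J. Kiwi, J. Milnor, *Cubic polynomial maps with periodic critical orbit, Part II: Escape regions*, Conform. Geom. Dyn. 14 (2010).

[BM] A. Bonifant, J. Milnor, *Cubic polynomial maps with periodic critical orbit, Part III: Tessellations and orbit portraits*, arXiv:2503.08868.

[DH] A. Douady, J. Hubbard, *Étude dynamique des polynômes complexes*, Publ. Math. Orsay, 1984–85.

[GM] L. Goldberg, J. Milnor, *Fixed points of polynomial maps II*, Ann. Sci. École Norm. Sup. 26 (1993).

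[M1] J. Milnor, *Dynamics in One Complex Variable*, 3rd ed., Princeton University Press, 2006.

[M2] J. Milnor, *Cubic polynomial maps with periodic critical orbit, Part I*, in *Complex Dynamics: Families and Friends*, A K Peters, 2009.

[P1] N. Patra, *On irreducibility of prefixed algebraic sets in moduli spaces of prime degree polynomials*, arXiv:2305.04778.

[P2] N. Patra, *Irreducibility of eventually 2-periodic curves in the moduli space of cubic polynomials*, arXiv:2305.19944.

[PR] C. Petersen, G. Ryd, *Convergence of rational rays in parameter spaces*, in *The Mandelbrot Set, Theme and Variations*, Cambridge University Press, 2000.
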